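\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\He}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Stop}{Stop}
\DeclareMathOperator{\Top}{Top}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title[Non-negative kernels without Ahlfors regularity]{On non-negative kernels in the Heisenberg group without Ahlfors regularity}
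\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chousionis, Li and Zhang proved that a $1$-Ahlfors regular subset of the Heisenberg group $\He$ lies in a regular curve if the kernel $K_4(x,y,z)=z^2\|(x,y,z)\|^{-5}$ is $L^2$-bounded on it. We remove the regularity assumption. For every finite measure $\mu$ whose support has diameter at most $R$ there is a regular curve $\Gamma$ such that
$$\mu(\He\setminus\Gamma)^2\le CR\iint K_4(p^{-1}q)\,d\mu(p)\,d\mu(q),$$
where $C$ and the regularity constant of $\Gamma$ are absolute.

We then show that a set of finite length is rectifiable if and only if its $K_4$-potential is finite almost everywhere on it. We also characterize, by a Carleson condition on $\beta$-numbers, the measures of linear growth for which $K_4$ is $L^2$-bounded.

Finally, we construct a purely unrectifiable regular set on which all the kernels $K_\alpha$ with $\alpha>4$ are $L^2$-bounded. Together with a theorem of Zhang, this shows that $4$ is the only exponent which characterizes uniform rectifiability.
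\end{abstract}
\maketitle

\section{Introduction and preliminaries}

By the work of David \cite{D} and of Mattila, Melnikov and Verdera \cite{MMV}, the Cauchy transform detects which $1$-Ahlfors regular subsets of the plane lie in regular curves. Two further results take this theory beyond regular sets. The David--L\'eger theorem \cite{Le} implies that a set of finite length on which the Cauchy transform is bounded must be rectifiable. Azzam and Tolsa \cite{AT}, building on \cite{To}, described the measures of linear growth with bounded Cauchy transform in terms of $\beta$-numbers. In both cases the main difficulty is that no lower bound on the density is available. We prove counterparts of these results in the Heisenberg group.

Let $\He$ be $\R^3$ with the product
$$(x,y,z)\cdot(x',y',z')=\big(x+x',y+y',z+z'+\tfrac12(xy'-yx')\big)$$
and the metric $d(p,q)=\|p^{-1}q\|$, where $\|(x,y,z)\|=((x^2+y^2)^2+z^2)^{1/4}$. Balls are closed, measures are Borel, and $\pi(x,y,z)=(x,y)$. A \emph{horizontal line} is a left translate of a line through $0$ in the $xy$-plane.

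A \emph{curve} is a compact connected set $\Gamma$ of finite length $\cH^1(\Gamma)$, or equivalently a Lipschitz image of $[0,1]$. It is \emph{$M$-regular} if $\cH^1(\Gamma\cap B(p,r))\le Mr$ for all $p$ and $r$. A Borel set $E$ is \emph{$1$-Ahlfors regular} with constant $A$ if $r/A\le\cH^1(E\cap B(p,r))\le Ar$ for $p\in E$ and $0<r\le\diam E$. A set is \emph{$1$-rectifiable} if countably many curves cover $\cH^1$-almost all of it, and \emph{purely $1$-unrectifiable} if it meets every curve in an $\cH^1$-null set.

Chousionis and Li \cite{CL} introduced the non-negative kernels
$$K_\alpha(p)=\frac{|z|^{\alpha/2}}{\|p\|^{\alpha+1}},\qquad p=(x,y,z),\quad\alpha>0.$$
All our kernels are given the value $0$ at the singularity.

\begin{defn}
The \emph{potential} and the \emph{energy} of a measure $\mu$ are
$$T\mu(p)=\int K_4(p^{-1}q)\,d\mu(q),\qquad\cE(\mu)=\int T\mu\,d\mu .$$
The singular integral operator (SIO) of a kernel $K$ is \emph{bounded in $L^2(\mu)$} if the operators $f\mapsto\int_{d(p,q)>\ve}K(p^{-1}q)f(q)\,d\mu(q)$ are bounded in $L^2(\mu)$ uniformly in $\ve>0$. For $K=K_4$ we denote the best bound by $\|T\|_\mu$. We write $L^2(E)$ and $\|T\|_E$ when $\mu=\cH^1|_E$.
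\end{defn}

By monotone convergence, $\cE(\mu|_F)\le\|T\|_\mu\,\mu(F)$ for every Borel set $F$.

It was shown in \cite{CL} that $K_8$ is bounded on regular curves, and that a regular set on which $K_2$ is bounded lies in a regular curve. F\"assler and Orponen \cite[Theorem 1.7]{FO} lowered the first exponent to $4$. Chousionis, Li and Zhang \cite[Theorem 1.3]{CLZ} raised the second one to $4$. Hence $K_4$ is \emph{good}: it is bounded on a $1$-Ahlfors regular set exactly when the set lies in a regular curve. Zhang \cite{Z} has since shown that boundedness on regular curves fails for all $\alpha<4$, the range $\alpha<2$ being in \cite{CLZ}. All these results concern Ahlfors regular sets. Our main theorem has no density, growth or doubling hypothesis.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. If $\mu$ is a finite measure on $\He$ and $\diam\supp\mu\le R$, then there is a $C$-regular curve $\Gamma$ of length at most $CR$ such that
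$$\mu(\He\setminus\Gamma)^2\le CR\,\cE(\mu).$$
\end{thm}

The exponents are forced by homogeneity, and the two sides are comparable for Lebesgue measure on a ball of diameter $R$. Points of large density can always be covered, at a cost in length.

\begin{thm}\label{cover}
Let $\mu$ be a finite measure with $\cE(\mu)<\infty$, and let $\lambda,R>0$. Suppose that $\diam F\le R$ and that $\mu(B(p,r))\ge\lambda r$ for all $p\in F$ and $0<r\le R$. Then $F$ lies in a curve of length at most $C(R+\lambda^{-2}\cE(\mu))$.

Moreover, a bounded $1$-Ahlfors regular set $E$ with constant $A$ and $\|T\|_E<\infty$ lies in a $C(1+A^3\|T\|_E)$-regular curve.
\end{thm}

The last statement is \cite[Theorem 1.3]{CLZ} with a constant which is linear in the operator norm; see Remark \ref{unbounded} for unbounded sets. Theorems \ref{main} and \ref{cover} are proved in Sections \ref{sec:core} and \ref{sec:regular}. The argument in \cite{CLZ} passes through Menger curvature and a theorem from \cite{FV} about regular sets. We instead build the curve directly, by an induction on scales. Cutting a set in two and paying for the excess length is familiar from Jones' traveling salesman theorem \cite{J}, especially from its proof in \cite{BP}. The closest Euclidean relative of Theorem \ref{main} that we know is the Reifenberg theorem for measures of Edelen, Naber and Valtorta \cite{ENV}.

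In Section \ref{sec:rect} we obtain a David--L\'eger theorem for $K_4$, together with its converse.

\begin{thm}\label{rect}
Let $\mu$ be a finite measure on $\He$.
\begin{enumerate}
\item If $\mu$ is carried by a set of $\sigma$-finite $\cH^1$ measure, then countably many curves cover $\mu$-almost all of $\{T\mu<\infty\}$.
\item On every curve, $T\mu$ is finite $\cH^1$-almost everywhere.
\end{enumerate}
\end{thm}

\begin{cor}\label{leger}
A Borel set $E$ with $\cH^1(E)<\infty$ is $1$-rectifiable if and only if
$$\int_EK_4(p^{-1}q)\,d\cH^1(q)<\infty\qquad\text{for $\cH^1$-a.e. }p\in E.$$
In particular, if the SIO of $K_4$ is bounded in $L^2(E)$, then $E$ is $1$-rectifiable.
\end{cor}

The hypothesis in (1) holds whenever $\limsup_{r\to0}\mu(B(p,r))/r>0$ almost everywhere. Lebesgue measure on a ball shows that it cannot be dropped. Badger, Li and Zimmerman \cite{BLZ} characterized rectifiable measures in Carnot groups by positive \emph{lower} density and the finiteness of a Jones function. Hahlomaa \cite{H} proved the David--L\'eger theorem for Menger curvature in metric spaces. His method, combined with the curvature estimates of \cite{CL}, may give another route to the sufficiency in Corollary \ref{leger}.

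We next turn to $L^2$ boundedness. For a ball $B$ of radius $r$ let
$$\beta_\mu(B)^2=\inf_L\frac1r\int_B\left[\Big(\frac{\dist(\pi q,\pi L)}{r}\Big)^2+\Big(\frac{d(q,L)}{r}\Big)^4\right]d\mu(q),$$
where $L$ runs over horizontal lines. This is an integral form of the stratified $\beta$-numbers of Li \cite{Li}; compare \cite{BLZ}. Put
$$J(\mu)=\int\!\!\int_0^\infty\beta_\mu(B(p,s))^2\,\frac{ds}{s}\,d\mu(p).$$
The following analogue of the theorem of Azzam and Tolsa is proved in Section \ref{sec:L2}.

\begin{thm}\label{L2}
Suppose that $\mu(B(p,r))\le r$ for all $p$ and $r$. The SIO of $K_4$ is bounded in $L^2(\mu)$ if and only if there is $M$ such that, for all $r>0$ and all balls $B$ of radius $r$,
\begin{equation}\label{carleson}
\int_B\int_0^r\beta_\mu(B(p,s))^2\,\frac{ds}{s}\,d\mu(p)\le M\mu(2B).
\end{equation}
If $\mu$ is also finite, then $C^{-1}\cE(\mu)\le J(\mu)\le C(\cE(\mu)+\mu(\He))$ with $C$ absolute.
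\end{thm}

Linear growth is not a consequence of boundedness, since $K_4$ gives the zero operator for any measure on a horizontal line. We do not characterize boundedness without it.

Lastly, we ask which other kernels are good. Zhang \cite{Z} considered
$$K_\Phi(p)=\frac1{\|p\|}\Phi\Big(\frac{|z|^{1/2}}{\|p\|}\Big),$$
where $\Phi:[0,1]\to[0,\infty)$ is continuous and nondecreasing and $\Phi(0)=0$. The main theorem of \cite{Z} says that $K_\Phi$ is bounded on every regular curve if and only if $\Phi(u)=O(u^4)$. In Section \ref{sec:example} we settle the other half of the question.

\begin{thm}\label{example}
If $\Phi(u)=O(u^4)$ and $\liminf_{u\to0}\Phi(u)/u^4=0$, then the SIO of $K_\Phi$ is bounded in $L^2(E)$ for some compact, $1$-Ahlfors regular, purely $1$-unrectifiable set $E$.
\end{thm}

The choice $\Phi(u)=u^4/\log(e/u)$ gives one set for all $\alpha>4$. Comparable non-negative kernels are bounded on the same sets, so Theorem \ref{example} and \cite{FO,CLZ,Z} give a complete classification.

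\begin{cor}
The kernel $K_\Phi$ is good if and only if $\Phi(u)\asymp u^4$ on $[0,1]$. In particular, $K_\alpha$ is good if and only if $\alpha=4$.
\end{cor}

We end this section with notation and tools. Unless we say otherwise, $C$, $c$ and the constants in $\lesssim$ and $\asymp$ are positive and absolute. Write $u\wedge v=u_1v_2-u_2v_1$, and let
$$\omega(p,q)=z_q-z_p-\tfrac12\,\pi p\wedge\pi q$$
be the third coordinate of $p^{-1}q$. Thus $K_4(p^{-1}q)=\omega(p,q)^2/d(p,q)^5$. Both $\omega$ and $d$ are invariant under left translations and rotations about the $z$-axis, whose compositions we call \emph{motions}. Direct computation gives the identity behind the $NH^2$ triangle inequality of \cite{CL}:
\begin{equation}\label{cocycle}
\omega(p,p')+\omega(p',q)-\omega(p,q)=\tfrac12(\pi q-\pi p)\wedge(\pi p'-\pi p).
\end{equation}
Every Lipschitz path $\gamma$ is horizontal. That is, with $v=\pi\circ\gamma$,
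\begin{equation}\label{area}
\omega(\gamma(s),\gamma(t))=\frac12\int_s^t(v(u)-v(s))\wedge v'(u)\,du.
\end{equation}

Any two points $p,q$ can be joined by at most five horizontal segments of total length at most $C_0d(p,q)$, where $C_0\ge1$ is absolute. We also use three standard facts; see \cite{AO,AmT}. A curve which contains $p$ and leaves $B(p,r)$ has length at least $r$ in that ball. Curves of bounded length through a common point subconverge in the Hausdorff metric to a curve, and length is lower semicontinuous under this convergence (Go\l\k{a}b's theorem). If $f$ is real and $1$-Lipschitz and $F$ is a Borel subset of a curve, then $\int\#(F\cap f^{-1}(s))\,ds\le\cH^1(F)$ (Eilenberg's inequality).

Every nonempty closed set $F\subset\He$ has a system of \emph{dyadic cubes} \cite{Ch,HK}. These are nested Borel partitions of $F$, indexed by generations $k\in\mathbb Z$. A cube $Q$ of generation $k$ has side $\ell(Q)=\varrho^k$ and a center $p_Q\in Q$ with
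\begin{equation}\label{cubes}
F\cap B(p_Q,2c_0\ell(Q))\subset Q\subset B(p_Q,\ell(Q)).
\end{equation}
Here $\varrho,c_0\in(0,1/5]$ are absolute. Cubes of different generations are regarded as different, and each cube has boundedly many children.

\begin{lem}\label{moments}
Let $\nu$ be a measure of mass $m\in(0,\infty)$ on a ball $B$ of radius $r$. After a motion, $B\subset B(0,2r)$, and the numbers $X=\int x^2d\nu$, $Y=\int y^2d\nu$, $Z=\int z^2d\nu$ satisfy
$$Y\le X,\qquad\iint\omega^2\,d\nu\,d\nu=2mZ+\tfrac12XY.$$
\end{lem}

\begin{proof}
Motions are affine maps of $\R^3$ and balls are convex. So the Euclidean barycenter of $\nu$ lies in $B$, and we move it to $0$. Rotate so that $\int xy\,d\nu=0$ and $Y\le X$. Now expand $(z'-z-\frac12(xy'-yx'))^2$. All mixed terms integrate to zero.
\end{proof}

Let $\mu$ have finite mass and energy, and let $A_i$ be countably many disjoint Borel sets of positive measure. Choose independent random points $a_i\in A_i$ with laws $\mu|_{A_i}/\mu(A_i)$, and replace each $\mu|_{A_i}$ by an atom of mass $\mu(A_i)$ at $a_i$. We say that the resulting measure $\nu$ is obtained by \emph{collapsing} the sets $A_i$. An atom has no self-energy, so the expectations satisfy
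\begin{equation}\label{collapse}
\mathbf E\,\nu=\mu,\qquad\mathbf E\,\cE(\nu)=\cE(\mu)-\sum_i\cE(\mu|_{A_i}).
\end{equation}
In particular, for some choice of the points, $\cE(\nu)$ is at most the right-hand side.

\section{A curve which carries most of a measure}\label{sec:core}

The following proposition is the main step of the paper.

\begin{prop}\label{core}
Let $\mu$ be a finite measure on $B(o,\rho)$, and let $\lambda>0$. There is a curve $\Gamma\ni o$ with
$$\cH^1(\Gamma)+\lambda^{-1}\mu(\He\setminus\Gamma)\le C\big(\rho+\lambda^{-2}\cE(\mu)\big).$$
\end{prop}

We first treat measures $\nu$ with finite, possibly empty, support. For a finite set $S$ put
$$\Lambda(\nu;S)=\inf\{\cH^1(\Gamma)+\nu(\He\setminus\Gamma):\Gamma\supset S\text{ a curve}\}.$$
For $s>0$ and $a\in\He$ define
\begin{gather*}
V_s(a,\nu)=\int\omega(a,q)^2\big(d(a,q)^{-4}-s^{-4}\big)_+\,d\nu(q),\\
W_s(\nu)=\iint\frac{\omega^2}{d^5}\Big(1-\frac ds\Big)_+d\nu\,d\nu,\qquad U(\nu)=\iint\frac{\omega^2}{d^4}\,d\nu\,d\nu,
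\end{gather*}
where the integrands are zero on the diagonal. Both $V_s$ and $W_s$ increase with $s$ and $\nu$. Moreover $W_s$ is superadditive in $\nu$, and $W_s\le\cE$. If $\diam\supp\nu\le s'\le s$, then
\begin{equation}\label{Wgain}
W_s(\nu)-W_{s'}(\nu)=(1/s'-1/s)\,U(\nu).
\end{equation}

\begin{defn}
A \emph{link} is a tuple $(\nu,a,b,u,v)$, where $a,b\in\He$, $\ell:=|\pi b-\pi a|>0$, and $u,v\in\R^2$ are unit vectors, such that $\supp\nu\cup\{b\}\subset B(a,2\ell)$ and
\begin{equation}\label{walls}
(\pi q-\pi a)\cdot u\ge0,\qquad(\pi b-\pi q)\cdot v\ge0\qquad\text{for }q\in\supp\nu.
\end{equation}
Its \emph{length} is $\ell$, its \emph{direction} is $e=(\pi b-\pi a)/\ell$, and its \emph{budget} is
$$\Psi=\ell+M_1\ell\big(|u-e|^2+|v-e|^2\big)+M_2\frac{\omega(a,b)^2}{\ell^3}+M_3\big(V_{8\ell}(a,\nu)+V_{8\ell}(b,\nu)\big)+M_4W_{8\ell}(\nu).$$
\end{defn}

The absolute constants $1\le M_1\le M_2\le M_3\le M_4$ will be chosen large, in this order. A link is a piece of measure lying between two cuts, made at $a$ and $b$. When we cut it again, the error in each term of $\Psi$ will be paid for by a decrease in the later terms.

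\begin{lem}\label{link}
Let $\kappa=1/(6C_0)$. Every link satisfies $\kappa\Lambda(\nu;\{a,b\})\le\Psi$.
\end{lem}

\begin{proof}
\emph{Step 1: from links to balls.} Let $\supp\nu\subset B(o,\rho)$, and suppose that the lemma holds for links with measure $\nu$ and length $8\rho$. We claim that
\begin{equation}\label{ball}
\kappa\Lambda(\nu;\{o\})\le10\rho+M_4W_{128\rho}(\nu).
\end{equation}
If $m=\nu(\He)\le\rho$, take $\Gamma=\{o\}$. Otherwise use the coordinates of Lemma \ref{moments}, and write $U=U(\nu)$. Since $2mZ+\frac12XY\le16\rho^4U$, we have
$$Z\le8\rho^3U,\qquad Y\le\sqrt{XY}\le\rho^2\sqrt{32U}.$$
Take $a=(-4\rho,0,0)$, $b=(4\rho,0,0)$ and $u=v=(1,0)$. This is a link of length $8\rho$, and the terms of $\Psi$ with $M_1$ and $M_2$ vanish. A point $q=(x,y,z)\in\supp\nu$ is at distance at least $2\rho$ from $a$ and $b$, and $\omega(a,q)=z+2\rho y$, $\omega(b,q)=z-2\rho y$. So the term with $M_3$ is at most
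$$M_3\big(\rho^{-4}Z+\rho^{-2}Y\big)\le8M_3U/\rho+M_3\sqrt{32U}\le\rho+16M_3^2U/\rho .$$
If $M_4\ge2^{11}M_3^2$, then \eqref{Wgain} gives $\Psi\le9\rho+M_4W_{128\rho}(\nu)$. Joining $o$ to $a$ takes length at most $6C_0\rho=\rho/\kappa$, and \eqref{ball} follows.

\emph{Step 2: the induction.} Put $\delta=10^{-2}$, $\eta=10^{-6}$ and $t=1-\delta/2$. We induct on the least $n\ge0$ such that distinct atoms of $\nu$ are more than $4t^n\ell$ apart. If $n=0$ there is at most one atom, and $\Lambda(\nu;\{a,b\})\le4C_0\ell\le\Psi/\kappa$.

Let $n\ge1$. Both sides of the desired inequality are multiplied by $r$ if we apply the dilation $(x,y,z)\mapsto(rx,ry,r^2z)$ and multiply the measure by $r$. So we may assume that
$$\ell=1,\qquad a=0,\qquad b=(1,0,\zeta),\qquad e=(1,0),$$
where $\zeta=\omega(a,b)$. The lemma holds for links of length at most $t$ whose measure is a restriction of $\nu$. By Step 1, \eqref{ball} holds for restrictions of $\nu$ to balls of radius $\rho=1/50$. Note that $128\rho\le8$.

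\emph{Case 1: $\max(|u-e|,|v-e|)\ge1/2$ or $|\zeta|\ge\eta$.} Cover $B(a,2)$ by boundedly many balls of radius $\rho$ centered in it, and split $\nu$ among them. Apply \eqref{ball} to each part, and join the centers and $b$ to $a$. This gives $\kappa\Lambda(\nu;\{a,b\})\le C+M_4W_8(\nu)$, which is at most $\Psi$ if $M_1$ and $M_2$ are large.

From now on we assume that Case 1 does not occur. Put
$$h(q)=\big(\omega(a,q)^2+\omega(b,q)^2\big)^{1/2},\qquad H=\int h^2\,d\nu,\qquad G=\{q\in\supp\nu:h(q)\le\eta\}.$$
Then $\nu(\He\setminus G)\le\eta^{-2}H$. The support of $\nu$ is within distance $4\le8t$ of $a$ and $b$, so
\begin{equation}\label{Vgain}
V_8(a,\nu)+V_8(b,\nu)=V_{8t}(a,\nu)+V_{8t}(b,\nu)+cH.
\end{equation}
For $q=(x,y,z)$ we have $\omega(a,q)=z$ and $\omega(b,q)=z-\zeta-y/2$. Hence
\begin{equation}\label{yz}
|z|\le h(q),\qquad|y|\le3h(q)+2|\zeta|.
\end{equation}
Since $|u-e|,|v-e|<1/2$, condition \eqref{walls} gives $-|y|\le x\le1+|y|$ on $\supp\nu$. Therefore
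$$G\cup\{a,b\}\subset[-5\eta,1+5\eta]\times[-5\eta,5\eta]\times[-\eta,\eta].$$
Any two points $p,q$ of this box satisfy $|\omega(p,q)|\le8\eta$, and so
\begin{equation}\label{box}
d(p,q)\le|x_p-x_q|+10\eta+\sqrt{8\eta}\le|x_p-x_q|+\delta/2.
\end{equation}
Let $G_0=G\cap\{\delta\le x\le1-\delta\}$.

\emph{Case 2: $\nu(G_0)\le1$.} By \eqref{box}, $G\setminus G_0\subset B(a,\rho)\cup B(b,\rho)$. Apply \eqref{ball} in these two balls, join $a$ to $b$, and give up the remaining mass. We get
$$\kappa\Lambda(\nu;\{a,b\})\le20\rho+M_4W_8(\nu)+\kappa(2C_0+1+\eta^{-2}H)\le1+\eta^{-2}H+M_4W_8(\nu).$$
By \eqref{Vgain}, this is at most $\Psi$ if $M_3$ is large.

\emph{Case 3: $\nu(G_0)>1$.} Let $g(p)=\int\omega(p,q)^2d(p,q)^{-4}\,d\nu(q)$, so that $\int g\,d\nu=U:=U(\nu)$. By Chebyshev's inequality there is $w\in G_0$ with
$$h(w)^2\le2H,\qquad g(w)\le2U.$$
Let $\nu_0$ and $\nu_1$ be the restrictions of $\nu$ to $G\cap\{x\le x_w\}$ and $G\cap\{x>x_w\}$. By \eqref{box},
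$$(\nu_0,a,w,u,e)\qquad\text{and}\qquad(\nu_1,w,b,e,v)$$
are links, with lengths $\ell_0,\ell_1\in[\delta,t]$. Denote their directions by $e_0,e_1$ and their budgets by $\Psi_0,\Psi_1$. We estimate the five terms of $\Psi_0+\Psi_1$.

By Pythagoras' theorem and \eqref{yz},
$$\ell_0+\ell_1\le1+Cy_w^2,\qquad|e_i-e|^2\le Cy_w^2,\qquad y_w^2\le C(H+\zeta^2).$$
This controls the first term and the angles at the new cut. At the old cut we use $\ell_0\le t$:
$$\ell_0|u-e_0|^2\le t\big(|u-e|+|e-e_0|\big)^2\le|u-e|^2+\frac t{1-t}|e-e_0|^2,$$
and similarly for $\ell_1|v-e_1|^2$. Next,
$$\frac{\omega(a,w)^2}{\ell_0^3}+\frac{\omega(w,b)^2}{\ell_1^3}\le2\delta^{-3}H,\qquad V_{8\ell_0}(w,\nu_0)+V_{8\ell_1}(w,\nu_1)\le g(w)\le2U.$$
Finally, $V_{8\ell_0}(a,\nu_0)\le V_{8t}(a,\nu)$ and $V_{8\ell_1}(b,\nu_1)\le V_{8t}(b,\nu)$, and by \eqref{Wgain},
$$W_{8\ell_0}(\nu_0)+W_{8\ell_1}(\nu_1)\le W_{8t}(\nu)=W_8(\nu)-cU.$$
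Adding these estimates and using \eqref{Vgain}, we find
$$\Psi_0+\Psi_1+\eta^{-2}H\le\Psi+(CM_1-M_2)\zeta^2+(CM_2-cM_3)H+(2M_3-cM_4)U,$$
where $C$ and $c$ do not depend on the $M_i$. We choose $M_2,M_3,M_4$ so that the three coefficients are negative. Curves for the two new links share the point $w$. Hence, by the induction hypothesis,
$$\kappa\Lambda(\nu;\{a,b\})\le\Psi_0+\Psi_1+\nu(\He\setminus G)\le\Psi.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Replacing $\mu$ by $\mu/\lambda$, we may assume that $\lambda=1$. We may also assume that $\cE(\mu)<\infty$. Partition $B(o,\rho)$ into finitely many Borel sets of diameter at most $1/n$. Collapse those of positive measure to obtain $\nu_n$ with $\cE(\nu_n)\le\cE(\mu)$. By Lemma \ref{link} and \eqref{ball}, there are curves $\Gamma_n\ni o$ with
$$\cH^1(\Gamma_n)+\nu_n(\He\setminus\Gamma_n)\le C(\rho+\cE(\mu)).$$
Pass to a subsequence which converges to a curve $\Gamma$. For $s>0$ and large $n$ we have $\mu\{p:d(p,\Gamma)>s\}\le\nu_n(\He\setminus\Gamma_n)$. Apply Go\l\k{a}b's theorem and let $s\to0$.
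\end{proof}

\section{Regular curves}\label{sec:regular}

For a finite measure $\mu$ and $\lambda,R>0$ let
$$D(\mu,\lambda,R)=\{p:\mu(B(p,r))\ge\lambda r\text{ for all }0<r\le R\}.$$
This is a closed subset of $\supp\mu$. We first bound the mass outside it, and then cover it by a curve.

\begin{lem}\label{density}
If $\diam\supp\mu\le R$, then $\mu(\He\setminus D(\mu,\lambda,R))\lesssim\lambda R+\cE(\mu)/\lambda$.
\end{lem}

\begin{proof}
Take $\Gamma$ from Proposition \ref{core} with $\rho=R$, and attach a horizontal segment of length $2R$ to it. The mass outside $\Gamma$ satisfies the required bound. Each $p\in\Gamma\setminus D(\mu,\lambda,R)$ has a radius $r_p\le R$ with $\mu(B(p,r_p))<\lambda r_p$. By the $5r$-covering lemma, these points are covered by some of these balls $B(p_i,r_i)$, with the $B(p_i,r_i/5)$ disjoint. Their measure is at most $\lambda\sum r_i\le5\lambda\cH^1(\Gamma)\lesssim\lambda R+\cE(\mu)/\lambda$.
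\end{proof}

\begin{lem}\label{length}
Let $\cE(\mu)<\infty$, and let $F\subset D(\mu,\lambda,R)$ have diameter at most $R$. Then $F$ lies in a curve of length at most $C(R+\lambda^{-2}\cE(\mu))$. There is an absolute $\ve_0>0$ such that, if $T\mu\le\ve_0\lambda$ holds $\mu$-a.e., then $F$ lies in a curve of length at most $CR$.
\end{lem}

\begin{proof}
We may assume that $\lambda=1$ and, by Go\l\k{a}b's theorem, that $F$ is finite. Take dyadic cubes on $F$. There are boundedly many cubes $Q_0$ with $\varrho R<\ell(Q_0)\le R$. So it suffices to estimate the least length $L_0$ of a curve containing one of them.

Fix $n$ with $\varrho^n\#F\le R$. We only consider $Q_0$ and its descendants of generation at most $n$. Let $\widehat Q$ be the union of the balls $B(p_P,c_0\ell(P))$, where $P$ runs over $Q$ and its descendants. By \eqref{cubes}, the sets $\widehat Q$ are nested like the cubes, they are disjoint for disjoint cubes, and $\widehat Q\subset B(p_Q,2\ell(Q))$. Also $\mu(\widehat Q)\ge c_0\ell(Q)$.

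A \emph{tree} $\cT$ is a nonempty family of cubes which contains the parent of each of its members other than $Q_0$. Let $\cT_Q$ consist of $Q$ and its descendants in $\cT$. For a family $\mathcal A$ of cubes, let $L(\mathcal A)$ be the least length of a curve meeting $\widehat Q$ for all $Q\in\mathcal A$. We claim that
\begin{equation}\label{tree}
L(\cT)\le C_1\ell(Q_0)+C_2\cE(\nu)
\end{equation}
whenever $\nu$ has finite mass and energy and $\nu(\widehat Q)\ge c_0\ell(Q)$ for all $Q\in\cT$.

Call $Q$ \emph{cheap} if $\cE(\nu|_{\widehat Q})\le\ve^2\ell(Q)$, where $\ve$ is a small absolute constant. We first show, by induction from the leaves upward, that
\begin{equation}\label{cheap}
L(\cT_Q)\le C_1\ell(Q)\qquad\text{if all cubes of $\cT_Q$ are cheap.}
\end{equation}
Proposition \ref{core} with $\lambda=\ve$ gives a curve $\Gamma\ni p_Q$ with $\cH^1(\Gamma)\le C\ell(Q)$ and $\nu(\widehat Q\setminus\Gamma)\le C\ve\ell(Q)$. Let $P_i$ be the maximal cubes of $\cT_Q$ with $\widehat P_i\cap\Gamma=\emptyset$. They are proper descendants of $Q$, and $\sum\ell(P_i)\le C\ve\ell(Q)/c_0\le\ell(Q)/2$ for small $\ve$. By maximality, $\Gamma$ passes within $C\ell(P_i)$ of $\widehat P_i$. Therefore
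$$L(\cT_Q)\le C\ell(Q)+(C_1+C)\sum_i\ell(P_i)\le C_1\ell(Q)$$
if $C_1$ is large. This proves \eqref{cheap}.

We prove \eqref{tree} by induction on $\#\cT$. Collapsing the sets $\widehat Q$ of the leaves, we may assume that all leaves are cheap. If all cubes are cheap, use \eqref{cheap}. Otherwise let $Q$ be a minimal cube which is not cheap. Applying \eqref{cheap} to its children gives $L(\cT_Q)\le C\ell(Q)$. Delete the proper descendants of $Q$ to get a smaller tree $\cT'$. Collapse $\widehat Q$ to get $\nu'$ with $\cE(\nu')\le\cE(\nu)-\ve^2\ell(Q)$. The masses of the sets $\widehat P$, $P\in\cT'$, are unchanged. Hence
$$L(\cT)\le L(\cT')+C\ell(Q)\le C_1\ell(Q_0)+C_2\cE(\nu)+(C-C_2\ve^2)\ell(Q),$$
which gives \eqref{tree} if $C_2$ is large.

Now let $\cT$ be the full tree. A curve meeting all the sets $\widehat Q$ passes within $3\varrho^n$ of each point of $Q_0$. By the choice of $n$,
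\begin{equation}\label{L0}
L_0\le C(R+\cE(\nu)).
\end{equation}
Taking $\nu=\mu$ proves the first assertion.

For the second assertion we thin out $\mu$. Start with $\nu=0$ and go through the cubes from generation $n$ upward. Whenever $\nu(\widehat Q)<c_0\ell(Q)$, increase $\nu$ on $\widehat Q$ until equality holds, keeping $\nu\le\mu$. In the end $\nu(\He)=c_0\sum\ell(Q)$, where the sum is over the maximal cubes at which an increase occurred. If there is only one such cube, then $\nu(\He)\le R$. Otherwise a curve containing $Q_0$ has length at least $c_0\ell(Q)$ in each of the disjoint balls $B(p_Q,c_0\ell(Q))$, so $\nu(\He)\le L_0$. Thus
$$\cE(\nu)\le\int T\mu\,d\nu\le\ve_0(R+L_0).$$
Since $L_0<\infty$, \eqref{L0} gives $L_0\lesssim R$ when $\ve_0$ is small.
\end{proof}

The passage from local coverings to a regular curve is known; see \cite{DS} in Euclidean spaces and \cite{FV} in metric spaces. We include a proof in order to keep track of the constant.

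\begin{lem}\label{regular}
Let $F$ be compact and $M\ge1$. Suppose that every set $F\cap B(p,r)$ lies in a curve of length at most $Mr$. Then a shortest curve $\Gamma\supset F$ is $CM$-regular.
\end{lem}

\begin{proof}
A shortest curve exists by Go\l\k{a}b's theorem. Fix $p$, put $g(r)=\cH^1(\Gamma\cap B(p,r))/r$, and suppose that $g(r)>0$. By Eilenberg's inequality there is $s\in(r,2r)$ such that $S=\{q\in\Gamma:d(p,q)=s\}$ has at most $2g(2r)$ points. Join $p$ to each point of an $r/(4C_0)$-net of $B(p,2r)$, and join each point of $S$ to the net. Attach a curve containing $F\cap B(p,2r)$. This gives a curve $\Gamma'$ of length at most $CMr+rg(2r)/2$.

The set $\Gamma'\cup\{q\in\Gamma:d(p,q)\ge s\}$ is compact and contains $F$. It is connected, because a relatively open and closed subset of it which misses $\Gamma'\supset S$ is a proper open and closed subset of $\Gamma$. By minimality, $g(r)\le CM+g(2r)/2$. Since $g(r)\to0$ as $r\to\infty$, iteration gives $g\le2CM$.
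\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\cE(\mu)=0$, then $\omega$ vanishes on $\supp\mu\times\supp\mu$. By \eqref{cocycle}, the support then lies in a horizontal segment. So let $0<\cE(\mu)<\infty$, and put
$$\lambda=(\cE(\mu)/R)^{1/2},\qquad\mu'=\mu|_{\{T\mu\le\ve_0\lambda\}},\qquad F=D(\mu',\lambda,R).$$
Chebyshev's inequality and Lemma \ref{density} give
$$\mu(\He\setminus F)\lesssim\lambda R+\cE(\mu)/\lambda=2(R\,\cE(\mu))^{1/2}.$$
Apply the second part of Lemma \ref{length} to $\mu'$, with $\min(2r,R)$ in place of $R$. It shows that each $F\cap B(p,r)$ lies in a curve of length at most $C\min(r,R)$. Lemma \ref{regular} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
The first statement is part of Lemma \ref{length}. For the second, let $p\in E$ and apply the first to
$$F=E\cap B(p,r),\qquad R=\diam F,\qquad\lambda=1/A,\qquad\mu=\cH^1|_{E\cap B(p,3r)}.$$
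Since $\cE(\mu)\le3A\|T\|_E\,r$, the closure of $E$ satisfies the hypothesis of Lemma \ref{regular} with $M=C(1+A^3\|T\|_E)$.
\end{proof}

\begin{remark}\label{unbounded}
If $E$ is unbounded, the same proof gives $CM$-regular curves $\Gamma_n\supset E\cap B(0,n)$. Along a subsequence, $\cH^1|_{\Gamma_n}$ converges weakly to a measure $\sigma$, and $\Gamma_n$ converges locally to $\Gamma=\supp\sigma\supset E$. On $\Gamma$ we have $r\lesssim\sigma(B(p,r))\lesssim Mr$, so $\cH^1|_\Gamma\lesssim\sigma$. All components of $\Gamma$ are unbounded, so there are at most $CM$ of them. Joining them gives a closed connected $CM$-regular set containing $E$, that is, an unbounded regular curve.
\end{remark}

\section{A SIO whose finiteness characterizes $1$-rectifiability}\label{sec:rect}

\begin{proof}[Proof of Theorem \ref{rect}(1)]
Remove from $\{T\mu<\infty\}$ a countable union of curves of maximal $\mu$-measure. If the rest has positive measure, then it contains a Borel set $F$ of positive measure such that $\cH^1(F)<\infty$ and $T\mu$ is bounded on $F$. The measure $\nu=\mu|_F$ has finite energy and vanishes on curves.

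Given $s>0$, partition $F$ into Borel sets $F_i$ of diameter at most $s$ with $\sum\diam F_i\le\cH^1(F)+1$. Theorem \ref{main} gives $\nu(F_i)^2\le C\diam(F_i)\,\cE(\nu|_{F_i})$. By the Cauchy--Schwarz inequality,
$$\nu(F)^2\le C(\cH^1(F)+1)\iint_{d(p,q)\le s}K_4(p^{-1}q)\,d\nu(p)\,d\nu(q).$$
The right side tends to $0$ with $s$, which is a contradiction.
\end{proof}

For the converse we need a standard maximum principle. Call a symmetric function $k\ge0$ on $\He\times\He$, zero on the diagonal, \emph{admissible} if $k\le C_k/d$ and
$$|k(p,q)-k(p',q)|\le C_k\frac{d(p,p')}{d(p,q)^2}\qquad\text{when }d(p,q)\ge2d(p,p')>0.$$
By \eqref{cocycle}, $\varphi(|\omega|/d^2)/d$ is admissible for every Lipschitz $\varphi:[0,1]\to[0,\infty)$. This includes $K_4(p^{-1}q)$. Write $T_k\sigma(p)=\int k(p,q)\,d\sigma(q)$. If $d(p,p')\le200r$, then
\begin{equation}\label{tail}
\int_{d(p,q)>r}k(p,q)\,d\sigma(q)\le T_k\sigma(p')+CC_k\sup_{s>0}\frac{\sigma(B(p,s))}s.
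\end{equation}
To see this, use the size bound for $d(p,q)\le400r$ and the smoothness bound on the remaining dyadic annuli.

\begin{lem}\label{max}
Suppose that $\sigma(B(p,r))\le Ar$ for all $p$ and $r$, and that $\sigma$ is carried by a set $G$ on which $T_k\sigma\le N$. Then $T_k\sigma\le N+CC_kA$ everywhere.
\end{lem}

\begin{proof}
For $r>d(p,G)/2$ apply \eqref{tail} with a suitable $p'\in G$. Then let $r$ decrease to $d(p,G)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rect}(2)]
Write the curve as the image of a path $\gamma:[0,l]\to\He$ parametrized by arclength. We begin with a classical Plancherel estimate, which is a soft substitute for \cite[Theorem 1.7]{FO}. Extend $v=\pi\circ\gamma$ to a compactly supported $1$-Lipschitz function on $\R$. For $0\le s<s+h\le l$, put $m=(v(s+h)-v(s))/h$ and $w(u)=v(u)-v(s)-(u-s)m$. Integration by parts in \eqref{area} gives $\omega(\gamma(s),\gamma(s+h))=\frac12\int_s^{s+h}w\wedge(v'+m)\,du$. Hence
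$$\omega(\gamma(s),\gamma(s+h))^2\le h^2\int_0^1|v(s+\tau h)-(1-\tau)v(s)-\tau v(s+h)|^2\,d\tau .$$
By Plancherel's theorem,
$$\int_0^l\!\!\int_0^l\frac{\omega(\gamma(s),\gamma(t))^2}{|s-t|^5}\,dt\,ds\lesssim\int|\hat v(\xi)|^2\int_0^\infty\min(1,h^4\xi^4)\frac{dh}{h^3}\,d\xi\lesssim\|v'\|_2^2<\infty.$$

The metric derivative of $\gamma$ is $1$ almost everywhere. So almost all of $[0,l]$ is covered by countably many compact sets $S$ on which $d(\gamma(s),\gamma(t))\ge|s-t|/2$ and the inner integral on the left is bounded. Let $\sigma$ be the image under $\gamma$ of Lebesgue measure on such an $S$. Then $\sigma(B(p,r))\le4r$, and $T\sigma$ is bounded on $\gamma(S)$. By Lemma \ref{max} it is bounded everywhere, so
$$\int T\mu\,d\sigma=\int T\sigma\,d\mu<\infty.$$
Since $\cH^1|_{\gamma(S)}\le\sigma$, the result follows.
\end{proof}

Corollary \ref{leger} is the case $\mu=\cH^1|_E$.

\section{$L^2$ boundedness for measures with linear growth}\label{sec:L2}

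We start with a form of the non-homogeneous $T1$ theorem; compare \cite{HM}. For non-negative kernels the usual good-$\lambda$ argument gives a short proof.

\begin{lem}\label{T1}
Let $k$ be admissible, and let $\mu(B(p,r))\le r$ for all $p$ and $r$. If $\iint_{B\times B}k\,d\mu\,d\mu\le M\mu(2B)$ for all balls $B$, then $f\mapsto T_k(f\mu)$ is bounded in $L^2(\mu)$.
\end{lem}

\begin{proof}
Here constants may depend on $C_k$. The kernels $k\min(1,d/\ve)$ are uniformly admissible, so we may assume that $k$ is bounded. Let $f\ge0$ be bounded with compact support, and put $g=T_k(f\mu)$. Then $g$ is lower semicontinuous, bounded, and $O(1/\|p\|)$ at infinity. Hence $g\in L^2(\mu)$. The operator
$$\cM f(p)=\sup_{B\ni p}\frac1{\mu(5B)}\int_Bf\,d\mu$$
is bounded in $L^2(\mu)$, by the $5r$-covering lemma and interpolation.

Fix $t>0$. Cover the bounded open set $\Omega=\{g>t\}$ by balls $B_i=B(p_i,r_i)$ with $r_i=d(p_i,\Omega^c)/100$, such that the balls $\frac15B_i$ are disjoint. The balls $10B_i\subset\Omega$ have bounded overlap. For $N$ large and $\tau$ small let
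$$Z_i=\{p\in B_i:g(p)>3t,\ \cM f(p)\le\tau t\},\qquad G_i=\{p\in B_i:T_k(\mu|_{B_i})(p)\le N\}.$$
Then $\mu(B_i\setminus G_i)\le M\mu(2B_i)/N$, and $T_k(\mu|_{G_i})\le N+C$ everywhere by Lemma \ref{max}. Applying \eqref{tail} with $r=r_i$ and $p'\notin\Omega$ shows that $T_k(f\mu|_{2B_i})>t$ on $Z_i$. So, if $Z_i\ne\emptyset$,
$$t\mu(Z_i\cap G_i)\le\int_{2B_i}f\,T_k(\mu|_{G_i})\,d\mu\le(N+C)\tau t\,\mu(10B_i).$$
Sum over $i$, and choose first $N$ and then $\tau$. We get $\mu\{g>3t,\cM f\le\tau t\}\le\frac1{18}\mu\{g>t\}$. Integration against $t\,dt$ gives $\|g\|_2^2\le18\tau^{-2}\|\cM f\|_2^2$.
\end{proof}

Next we compare energy and $\beta$-numbers on a single ball. For a ball $B$ of radius $r$ put
$$I(B)=r^{-5}\iint_{B\times B}\omega^2\,d\mu\,d\mu,\qquad j(B)=\mu(B)\beta_\mu(B)^2.$$
A line through the center shows that $\beta_\mu(B)^2\le2\mu(B)/r$. For $0<\eta<1$, call $B$ \emph{$\eta$-concentrated} if some ball of radius $\eta r$ carries at least half of $\mu|_B$.

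\begin{lem}\label{oneball}
We always have $I(B)\lesssim j(B)$. If $B$ is not $\eta$-concentrated, then $j(B)\lesssim\eta^{-4}I(B)$.
\end{lem}

\begin{proof}
Let $L$ be the $x$-axis, and write $\tilde z=z-xy/2$. Then
$$\omega(p,q)=\tilde z_q-\tilde z_p+\tfrac12(x_q-x_p)(y_p+y_q).$$
Taking $p\in L$ shows that $|\tilde z_q|\le2d(q,L)^2$ and $d(q,L)^4\le y_q^4+\tilde z_q^2$. So for $p,q\in B$,
$$\omega(p,q)^2\lesssim r^2(y_p^2+y_q^2)+d(p,L)^4+d(q,L)^4.$$
Every horizontal line is the image of $L$ under a motion, and the first claim follows.

For the second, apply Lemma \ref{moments} to $\mu|_B$. Testing with $L$ gives $j(B)\lesssim m(r^{-3}Y+r^{-5}Z)$, and $mr^{-5}Z\le I(B)$. Since $B$ is not $\eta$-concentrated,
$$\tfrac12\eta^4r^4m\le\int_B\|q\|^4\,d\mu\le8r^2X+Z.$$
Multiply by $2Y$ and use $Y\le4r^2m$. This gives $\eta^4r^4mY\le16r^2XY+8r^2mZ\le32r^7I(B)$.
\end{proof}

Take dyadic cubes on $\He$. Put $B_Q=B(p_Q,2\ell(Q))$, and let $Q'$ denote the parent of $Q$. Note that $B(p_Q,5\ell(Q))\subset B_{Q'}$. The balls $B_Q$ of one generation have bounded overlap. Also $\beta_\mu(B_1)^2\le(r_2/r_1)^5\beta_\mu(B_2)^2$ for balls $B_1\subset B_2$ with radii $r_1\le r_2$. Therefore
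\begin{equation}\label{sums}
\cE(\mu)\asymp\sum_QI(B_Q),\qquad J(\mu)\asymp\sum_Qj(B_Q).
\end{equation}
In particular $\cE(\mu)\lesssim J(\mu)$ for every finite measure.

To handle the concentrated balls we stop at high and low density, as in the corona decompositions of \cite{To,AT}. Let $\mu$ have finite mass and energy, with $\mu(B(p,r))\le r$. Put $\Theta(Q)=\mu(Q)/\ell(Q)\le1$, and let $\tau>0$ be a small absolute constant. For a cube $S$ of positive measure, let $\Stop(S)$ consist of the maximal proper descendants $Q$ of positive measure which satisfy
$$\text{(HD)}\quad\Theta(Q)\ge2\Theta(S)\qquad\text{or}\qquad\text{(LD)}\quad\mu(B_Q)\le\tau\Theta(S)\ell(Q).$$
Fix $k_0$ with $\varrho^{k_0}\ge\mu(\He)$. Let $\Top_0$ consist of the cubes of generation $k_0$ with positive measure. Let $\Top_{n+1}=\bigcup_{S\in\Top_n}\Stop(S)$ and $\Top=\bigcup_n\Top_n$.

\begin{lem}\label{packing}
If $\tau$ is small enough, then $\sum_{S\in\Top}\Theta(S)\mu(S)\lesssim\cE(\mu)+\mu(\He)$.
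\end{lem}

\begin{proof}
For $S\in\Top$ put
$$\cE_S=\cE(\mu|_S)-\sum_{Q\in\Stop(S)}\cE(\mu|_Q),\qquad G_S=S\setminus\bigcup_{Q\in\Stop(S)}Q.$$
Then $\cE_S\ge0$, $\sum_S\cE_S\le\cE(\mu)$, and the sets $G_S$ are disjoint.

Let $\nu$ be the random measure obtained from $\mu|_S$ by collapsing the cubes of $\Stop(S)$, and let $\lambda=2\tau\Theta(S)$. Suppose that $Q\in\Stop(S)$ satisfies (LD). By \eqref{collapse} and Markov's inequality, $\nu(B_Q)<\lambda\ell(Q)$ with probability at least $1/2$. In that event the atom in $Q$ lies outside $D(\nu,\lambda,2\ell(S))$. Taking expectations in Lemma \ref{density}, we get
$$\Theta(S)\sum_{Q\in\Stop(S):\,\mathrm{(LD)}}\mu(Q)\le C\Theta(S)\big(\lambda\ell(S)+\cE_S/\lambda\big)\le C\tau\Theta(S)\mu(S)+C\cE_S/\tau.$$
Fix $\tau$ with $C\tau\le1/4$. The other cubes of $\Stop(S)$ satisfy (HD), so
$$\tfrac34\Theta(S)\mu(S)\le\tfrac12\sum_{Q\in\Stop(S)}\Theta(Q)\mu(Q)+C\cE_S+\mu(G_S).$$
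Let $s_n=\sum_{S\in\Top_n}\Theta(S)\mu(S)\le\mu(\He)$. Summing the last inequality gives $\frac14\sum_{n\le N}s_n\le\frac12s_{N+1}+C\cE(\mu)+\mu(\He)$ for all $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{L2}]
We first show that $J(\mu)\lesssim\cE(\mu)+\mu(\He)$ when the right side is finite. The cubes of generation $k$ contribute at most $C\mu(\He)^2\varrho^{-k}$ to $\sum j(B_Q)$. So the generations $k<k_0$ contribute at most $C\mu(\He)$, and the sum over $k\le n$ is finite for each $n$.

Call $Q$ \emph{doubling} if $\mu(B_{Q'})\le A\mu(B_Q)$. Otherwise $j(B_Q)\le A^{-1}\varrho^{-5}j(B_{Q'})$. For a large absolute $A$, the non-doubling cubes therefore contribute at most half of each sum over $k\le n$, and we may ignore them. Let $\eta$ be a small power of $\varrho$, to be fixed below. By Lemma \ref{oneball} and \eqref{sums}, the balls which are not $\eta$-concentrated contribute at most $C\eta^{-4}\cE(\mu)$.

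It remains to consider doubling cubes $Q$ of generation at least $k_0$ such that $B_Q$ is $\eta$-concentrated and $\mu(B_Q)>0$. For such $Q$ there is a cube $P$ with $\ell(P)=\eta\ell(Q)$ and $\mu(P\cap B_Q)\ge c\mu(B_Q)$. Let $P^*$ be its ancestor of side $\ell(Q)$, so that $B_{P^*}\subset B_{Q'}$. Let $S$ be the smallest member of $\Top$ among $P$ and its ancestors. If $\ell(S)>\ell(Q)$, then $P$ fails (HD) and $P^*$ fails (LD). This gives
$$c\mu(B_Q)\le\mu(P)<2\eta\Theta(S)\ell(Q)<\frac{2\eta}\tau\mu(B_{P^*})\le\frac{2\eta A}\tau\mu(B_Q),$$
which is false once $\eta\le c\tau/(2A)$. Hence $\eta\ell(Q)\le\ell(S)\le\ell(Q)$, and
$$j(B_Q)\le\mu(B_Q)^2/\ell(Q)\lesssim\Theta(S)\mu(S).$$
Since $S$ meets $B_Q$, each $S$ arises from boundedly many $Q$. Lemma \ref{packing} completes the bound for $J(\mu)$.

Now let $\mu$ be as in the theorem, not necessarily finite. If $\|T\|_\mu<\infty$, then the left side of \eqref{carleson} is at most
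$$J(\mu|_{2B})\lesssim\cE(\mu|_{2B})+\mu(2B)\le(\|T\|_\mu+1)\mu(2B).$$
Conversely, \eqref{carleson} gives
$$\cE(\mu|_B)\lesssim J(\mu|_B)\le M\mu(2B)+2\mu(B)^2\int_r^\infty\frac{ds}{s^2}\le(M+2)\mu(2B),$$
and Lemma \ref{T1} applies.
\end{proof}

\section{SIOs which do not detect $1$-rectifiability}\label{sec:example}

In this section we prove Theorem \ref{example}. We start from a horizontal von Koch-type curve, as in \cite{Ju,CLZ}. Our angles are not square summable, and we discard the surplus length at each stage.

Let $\theta_1\ge\theta_2\ge\dots>0$, where $\theta_1$ is smaller than a suitable absolute constant. Start with an oriented horizontal unit segment, of level $0$. Given a segment $I$ of level $k-1$, replace $\pi I$ by the polygon with the same endpoints whose four equal sides make angles $\theta_k,-\theta_k,-\theta_k,\theta_k$ with $\pi I$. The signed area between them is zero. By \eqref{area}, the polygon lifts to a horizontal \emph{zigzag} with the same endpoints as $I$. Its sides have length $4^{-k}/\cos\theta_k$. Their concentric subsegments of length $4^{-k}$ are the \emph{children} of $I$, and they have level $k$.

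Each infinite chain of successive children converges to a point. Let $E$ be the compact set of these points, and let $E_I$ be the part coming from chains through $I$. Let $\mu$ be the image on $E$ of the uniform probability measure on chains.

\begin{lem}\label{geometry}
The set $E$ is $1$-Ahlfors regular and $\mu\asymp\cH^1|_E$. Distinct sets $E_I$ of level $k$ are at distance at least $g_k=\theta_k^24^{-k}/5$.

Let $I$ have level $k-1$ and length $s$. For $p,q$ coming from different children of $I$, let $m(p,q)$ be the least $m\ge1$ with $d(p,q)\ge4^{-m}s$. The pairs with $m(p,q)=m$ have $\mu\times\mu$ measure at most $C4^{-2m}s^2$, and they satisfy
\begin{equation}\label{flat}
|\omega(p,q)|\le Cm\theta_k\,d(p,q)^2.
\end{equation}
\end{lem}

\begin{proof}
Normalize $I$ to be the unit segment of the $x$-axis, rescale $\mu$ accordingly, and put $\theta=\theta_k$ and $n=\lfloor1/\theta\rfloor$. Let $\Pi_m$ be the horizontal polygon obtained from $I$ after $m$ stages if the discarded pieces are left in place. Its sides make angles at most $m\theta$ with the $x$-axis. So for $m\le n$, each subarc of $\Pi_m$ is at most twice as long as its increment in $x$.

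For $p\in E_I$, let $p_m\in\Pi_m$ be the initial point of the $m$-th segment after $I$ in its chain. The points $p_j$ and $p_{j+1}$ are joined by part of a zigzag, with length at most $2\cdot4^{-j}$ and angles at most $(j+1)\theta$. In particular $d(p,p_m)\le3\cdot4^{-m}$.

Let $p,q$ come from different children. For $m\ge1$, the arc of $\Pi_m$ from $p_m$ to $q_m$ contains one of the three inner vertices of $\Pi_1$. It also contains the discarded arc around that vertex, whose length is $(1/\cos\theta-1)/4\ge\theta^2/8$. Since $\theta$ is small,
\begin{equation}\label{sep}
d(p,q)\ge\theta^2/16-6\cdot4^{-n}\ge\theta^2/20\ge4^{-n}.
\end{equation}
As $g_k$ decreases, this proves the separation claim.

The bound $\mu(B(p,r))\gtrsim r$ for $p\in E$ and $r\le\diam E$ is immediate, because a level $k$ piece has mass $4^{-k}$ and diameter at most $6\cdot4^{-k}$. For the upper bound, let $B$ be a ball containing at least two points of $E$. Take the smallest $I$ with $E\cap B\subset E_I$, and normalize as above. By \eqref{sep}, the radius $r$ of $B$ satisfies $2r\ge4^{-n}$. Consider the segments $n$ stages below $I$ whose pieces meet $B$. Their projections to the $x$-axis are disjoint, have length at least $4^{-n}/2$, and lie in an interval of length $Cr$. Each piece has mass $4^{-n}$, so $\mu(B)\lesssim r$. Regularity follows.

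Finally let $m(p,q)=m$. Then $m\le n$ by \eqref{sep}, and $d(p,q)\lesssim4^{-m}$. So the arc of $\Pi_m$ from $p_m$ to $q_m$ has length at most $C4^{-m}$. Thus $p$ and $q$ are within $C4^{-m}$ of an inner vertex of $\Pi_1$, which gives the measure bound. Extend this arc through the points $p_j,q_j$, $j\ge m$, to a path from $p$ to $q$. Along this path the total variation of $x$ is at most $C4^{-m}$. That of $y$ is at most $C\sum_{j\ge m}(j+1)\theta4^{-j}\lesssim m\theta4^{-m}$. By \eqref{area}, $|\omega(p,q)|$ is at most the product of the two variations. This is \eqref{flat}.
\end{proof}

\begin{lem}\label{unrect}
If $\sum\theta_k^2=\infty$, then $E$ is purely $1$-unrectifiable.
\end{lem}

\begin{proof}
Suppose that a curve $\Gamma$ has $\mu(\Gamma)=a>0$. It meets at least $a4^k$ sets $E_I$ of level $k$. For large $k$ it meets at least two of them. It then has length at least $g_k/4$ in each of the corresponding shells
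$$\{p:g_k/4<d(p,E_I)<g_k/2\}.$$
Shells of the same level are disjoint. So are shells of different levels, since $d(p,E)=d(p,E_I)$ on such a shell and $g_{k+1}\le g_k/4$. Thus every large level $k$ contributes at least $a\theta_k^2/20$ to $\cH^1(\Gamma)$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Put $\phi(s)=\Phi(\min(\sqrt s,1))$. This function is bounded and nondecreasing, $\phi(s)\lesssim s^2$, and $\liminf_{s\to0}\phi(s)/s^2=0$. From here on, implicit constants may depend on $\Phi$. The average $\varphi(s)=s^{-1}\int_s^{2s}\phi$ is Lipschitz on $[0,1]$, and $\phi(s)\le\varphi(s)\le\phi(2s)$. So $\tilde k=\varphi(|\omega|/d^2)/d$ is admissible and dominates $K_\Phi(p^{-1}q)$.

Let $I$ have level $k-1$ and length $s$. By Lemma \ref{geometry}, there is an absolute $C_3$ such that
\begin{equation}\label{cross}
\iint_{m(p,q)=m}\tilde k\,d\mu\,d\mu\lesssim s\,4^{-m}\phi(C_3m\theta_k).
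\end{equation}
So the pairs from different children of $I$ contribute $\lesssim\mu(E_I)\psi(\theta_k)$, where
$$\psi(\theta)=\sum_{m\ge1}4^{-m}\phi(C_3m\theta).$$
We claim that $\liminf_{\theta\to0}\psi(\theta)/\theta^2=0$. Given $N$, there are arbitrarily small $u$ with $\phi(u)\le N^{-3}u^2$. For $\theta=u/(C_3N)$ we get
$$\psi(\theta)\lesssim\phi(u)+\theta^2\sum_{m>N}m^24^{-m}\lesssim\theta^2/N,$$
which proves the claim.

Choose small numbers $t_1>t_2>\cdots$ with $\psi(t_j)\le2^{-j}t_j^2$. Let $(\theta_k)$ list each $t_j$ exactly $\lceil t_j^{-2}\rceil$ times. Then $\sum\theta_k^2=\infty$ and $\sum\psi(\theta_k)\le2$. By Lemma \ref{unrect}, $E$ is purely $1$-unrectifiable. Summing over $I$ and its descendants gives
$$\iint_{E_I\times E_I}\tilde k\,d\mu\,d\mu\lesssim\mu(E_I)\qquad\text{for every }I.$$

It remains to pass to balls. Let $B$ have radius $r\le1$ and meet $E$. It meets boundedly many sets $E_I$ of a level $l$ with $4^{-l}\asymp r$. The pairs inside one of these sets contribute $\lesssim r$. For pairs of points of $B$ in two different sets, apply \eqref{cross} to the smallest common ancestor. Only those $m$ with $4^{-m}s\le2r$ occur, so these pairs also contribute $\lesssim r$. Thus
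$$\iint_{B\times B}\tilde k\,d\mu\,d\mu\lesssim r\lesssim\mu(2B).$$
If $r>1$ and $B$ meets $E$, the integral is $\lesssim1\lesssim\mu(2B)$. Lemma \ref{T1}, applied to a constant multiple of $\mu$, completes the proof.
\end{proof}

\end{document}
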